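\documentclass[11pt]{article}
\usepackage[margin=1.08in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist{nosep}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sEnd}{\mathcal{E}\mathit{nd}}
\newcommand{\sHom}{\mathcal{H}\mathit{om}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
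\newcommand{\cX}{\mathcal X}
\newcommand{\m}{\mathfrak m}
\newcommand{\Sstab}{\mathbb S}
\newcommand{\Gstab}{\mathbb G}
\newcommand{\Qp}{\mathbf Q_p}
\newcommand{\Zp}{\mathbf Z_p}
\newcommand{\Gm}{\widehat{\mathbf G}_m}

\title{Morava Modules and $\cD$-Modules:\\Automatic Analyticity at Every Height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A=\mathbf F_{p^n}[[u_h,\ldots,u_{n-1}]]$ be the coordinate ring of a height stratum of Lubin--Tate space, and let $L_0$ be its completed fraction field. We prove that every continuous semilinear representation over $L_0$ of an open subgroup of the Morava stabilizer group becomes, after a Frobenius pullback, a convergent $\cD$-module on which the group acts by Taylor's formula. This holds for all primes, all $1\leq h<n$ and all ranks. As consequences we obtain an overconvergence theorem for Morava modules over $A$ and, for $n\geq3$, a Landweber filtration theorem in coheight one.

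The proof begins with a Remez inequality for stabilizer orbits. It is a quantitative form of Chai's invariant-prime conjecture on the special fiber, and we deduce it from the grading of $BP_*BP$. The inequality yields Taylor expansions of additive cocycles, and Frobenius descent shows that they converge. A vanishing statement on the Fargues--Fontaine curve settles rank one. An argument with differential operators then gives every rank.
\end{abstract}

\tableofcontents

\section{Statement and plan of the proof}

Fix a prime $p$ and integers $1\leq h<n$, and put $k=\mathbf F_{p^n}$, $r=n-h$, $q=p^h$. Let $H_n/k$ be the Honda formal group, $\cO_D=\End(H_n)$ and $D=\cO_D[1/p]$. The groups
\[
\Gamma_\ell=1+p^\ell\cO_D\ \subset\ \Sstab_n=\cO_D^\times\ \subset\ \Gstab_n=\Sstab_n\rtimes\Gal(k/\mathbf F_p)
\]
act on $E_0=W(k)[[u_1,\ldots,u_{n-1}]]$ and preserve $I_h=(p,u_1,\ldots,u_{h-1})$. By a \emph{Morava module} we mean a finitely generated $E_0$-module with a continuous semilinear action of $\Gstab_n$. The completed $E$-homology groups of a dualizable $K(n)$-local spectrum are examples \cite[Theorem 8.6]{HS}.

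Write
\[
A=E_0/I_h=k[[u]],\qquad u=(u_h,\ldots,u_{n-1}),\qquad \xi_g=gu-u\in A^r .
\]
Let $\m$ be the maximal ideal of $A$, let $v$ be the $\m$-adic order, and let $L_0$ be the completion of $\operatorname{Frac}A$ at $v$. The Hasse derivatives $\partial^I$, $I\in\mathbf N^r$, are defined by $f(u+T)=\sum T^I\partial^If$.

A \emph{stratification}, or $\cD$-module structure, on a finite-dimensional $L_0$-space is a family of additive operators $\nabla^I$ with
\[
\nabla^0=1,\qquad
\nabla^I(fx)=\sum_{J+K=I}\partial^Jf\,\nabla^Kx,\qquad
\nabla^I\nabla^K=\binom{I+K}{I}\nabla^{I+K}.
\]
It is \emph{convergent} if $v(\nabla^Ix)\geq v(x)-\rho|I|$ for some constant $\rho$. The valuation of a vector is the minimum over its coordinates in a chosen basis. We write $\varphi^*$ for Frobenius pullback and $c^{(p^m)}$ for the entrywise $p^m$th power of a matrix.

Two more pieces of notation enter the statement; both are recalled in Section \ref{sec:remez}. The generators $t_i$ of $BP_*BP$ define functions $\Sstab_n\to A$, and $t_i$ has weight $p^i-1$. The cocycle $\omega:\Gstab_n\to A^\times$ of the Lie algebra of the universal deformation can be raised to any power $\lambda\in\Zp\times\mathbf Z/(p^n-1)$. We write $M(\lambda)$ for the twist of $M$ by $\omega^\lambda$.

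\begin{theorem}[Main theorem]\label{thm:main}
For every prime $p$ and all $1\leq h<n$ the following hold.
\begin{enumerate}
\item Let $V$ be a finite-dimensional $L_0$-space with a continuous semilinear action of an open subgroup of $\Sstab_n$. For all large $m$, the pullback $\varphi^{m*}V$ has a unique convergent stratification such that
\begin{equation}\label{eq:taylor}
gx=\sum_I(gu-u)^I\,\nabla^Ix
\end{equation}
for all $x$ and all $g$ near $1$. Every convergent stratification arises from an action in this way. A linear map between two spaces satisfying \eqref{eq:taylor} is horizontal if and only if it commutes with an open subgroup.
\item Let $M$ be a finitely generated torsion-free $A$-module with a continuous semilinear action of an open subgroup of $\Sstab_n$. There is $\epsilon>0$ such that
\[
(g-1)M\subset\m^{\lfloor\epsilon q^\ell\rfloor}M\qquad(g\in\Gamma_\ell,\ \ell\gg0).
\]
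For $x\in M$ and $x^\vee\in\Hom_A(M,A)$ there are $m$ and $\epsilon>0$ such that, near $g=1$,
\[
x^\vee(gx)^{p^m}=\sum_Ea_E\,t^E(g),\qquad a_E\in\m^{\lfloor\epsilon\wt(t^E)\rfloor},
\]
where $t^E$ runs through the monomials in the $t_i$ with all exponents below $p^n$.
\item Let $n\geq3$ and $h=n-1$. Every Morava module killed by a power of $I_{n-1}$ has a finite filtration by Morava submodules whose quotients have the form
\[
(E_0/I_{n-1})(\lambda)\quad\text{or}\quad(E_0/I_n)(\lambda).
\]
\end{enumerate}
\end{theorem}

Landweber proved two theorems about $BP_*BP$-comodules \cite{Landweber}: one lists the invariant primes and the other describes the modules. The analog of the first for $E_0$ was proposed by Chai \cite{Chai} and by Hovey and Strickland \cite{HS}; see also \cite{BHN}. It was proved by Ma \cite{Ma} and appears in \cite{OpenAI}. Ma also reports an independent proof by N.~Li, which we have not seen. That theorem determines the support of a Morava module. It shows that every $p$-power torsion Morava module is filtered by torsion-free modules over the rings $E_0/I_h$, $1\leq h\leq n$.

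Theorem \ref{thm:main} concerns the structure of these pieces. A priori their matrix coefficients are just continuous functions on a group of dimension $n^2$. Up to Frobenius, they turn out to be power series in the $n-h$ functions $gu_i-u_i$. The resulting category of convergent $\cD$-modules does not involve the stabilizer group at all. The special-fiber case of the invariant-prime theorem follows from the first step of our proof (Remark \ref{rem:chai}).

Part (1) is a characteristic-$p$ counterpart of Sen's theory \cite{Sen}. The closest earlier notion is that of the super-H\"older vectors of Berger and Rozensztajn \cite{BR}, developed further by Porat \cite{Porat}. In our setting it corresponds to the elementary estimate \eqref{eq:holder}, which has $p^\ell$ in place of $p^{h\ell}$ and provides no connection. Invertible Morava modules over $E_0$ are treated in \cite{BSSW}. Part (3) is modeled on the triangularization of stratified modules over $k((u))$ by Matzat and van der Put \cite{MvdP}. From \cite{Ma} we take the idea of renormalizing valuations by $q^\ell$, together with two results quoted in Section \ref{sec:rank-one}. That section also uses the two-tower idea introduced in coheight one in \cite{BMR}.

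The theorem has two limits. It does not treat the characteristic-zero stratum. For $r\geq2$ it does not assert that the stratification is defined over $A[u_h^{-1}]$; what we prove over $A$ itself is part (2).

The proof has five steps.
\begin{enumerate}[label=(\arabic*)]
\item \emph{A Remez inequality.} A bounded power series that is small on a $\Gamma_\ell$-orbit is almost as small on a polydisc of comparable size. The reason is that the relations among the $t_i$ nearly preserve weight, while nearby formal groups are related by isomorphisms with radius of convergence close to $1$.
\item \emph{Taylor expansions.} For a cocycle $f$, the expression $f(\gamma g)-f(\gamma)-f(g)$ is analytic in $\gamma$ and nearly symmetric. The Remez inequality transfers the regularity from $\gamma$ to $g$. This produces a $p$-divisible formal group and shows that a Frobenius power of $f$ has a Taylor expansion.
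\item \emph{Convergence.} The estimates are uniform under Frobenius descent. Hence the expansions converge, and the class of representations satisfying part (1) is closed under extensions.
\item \emph{Rank one.} The obstruction is an equivariant character of $\cO_D$. We regard it as a section of a vector bundle on the Fargues--Fontaine curve and show that it vanishes.
\item \emph{Arbitrary rank.} The elements of $\Gamma_\ell$ are approximated by differential operators that almost commute with a fixed open subgroup. Such operators lie close to a subspace for which the theorem is already known. This reduces a minimal counterexample to its determinant.
\end{enumerate}

\section{A Remez inequality for stabilizer orbits}\label{sec:remez}

\subsection{Coordinates on the stabilizer group}

We use the Araki generators and give $v_i$ and $t_i$ weight $p^i-1$. Let $G$ be the universal $p$-typical law. The series $f(X)=X+_G\sum^G_{i\geq1}t_iX^{p^i}$ is a strict isomorphism to $G$ from the law with parameters $\eta_R(v_j)$. Modulo $I_h$, its compatibility with the $p$-series reads
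\[
\sum\nolimits^G_{i\geq0,\,j\geq h}t_i\,\eta_R(v_j)^{p^i}X^{p^{i+j}}
=\sum\nolimits^G_{i\geq0,\,j\geq h}v_j\,t_i^{p^j}X^{p^{i+j}},\qquad t_0=1;
\]
see \cite[Appendix A2.2 and \S6.1]{Ravenel}. Comparison of coefficients gives $\eta_R(v_h)=v_h$ and
\begin{equation}\label{eq:right-unit}
\eta_R(v_{h+i})=v_{h+i}+v_ht_i^q-v_h^{p^i}t_i+\Lambda_i\qquad(i\geq1).
\end{equation}
Here $\Lambda_i$ is a polynomial in the $v_j$ and $t_1,\ldots,t_{i-1}$, homogeneous of weight $qp^i-1$ and vanishing at $t=0$. If all $v_j$ with $j\neq n$ are set to zero, the same comparison gives inductively
\begin{equation}\label{eq:morava-rel}
\eta_R(v_{n+i})\equiv v_nt_i^{p^n}-v_n^{p^i}t_i
\pmod{\eta_R(v_{n+1}),\ldots,\eta_R(v_{n+i-1})}.
\end{equation}

Now specialize $v_j$ to $u_j$, where $u_n=1$ and $u_j=0$ for $j>n$. Then $G$ is the universal deformation over $A$. Let $\eta_j\in A[t_1,t_2,\ldots]$ be the image of $\eta_R(v_j)$ and put $\mathfrak a=(\eta_j:j>n)$. The weight of a polynomial will mean the largest weight of its monomials in the $t_i$. By \eqref{eq:morava-rel} there are elements
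\begin{equation}\label{eq:Ri}
R_i\in\mathfrak a,\qquad R_i\equiv t_i^{p^n}-t_i\pmod\m,\qquad \wt R_i\leq p^{n+i}-1 .
\end{equation}

An element $g\in\Sstab_n$ determines an isomorphism $X\mapsto f(\omega(g)X)$ from the law with parameters $gu$ to $G$. This defines $\omega(g)$ and $t_i(g)$; we put $\omega=1$ on the Galois group. The ideal $\mathfrak a$ vanishes at $t(g)$, and $g(u_j)=\omega(g)^{p^j-1}\eta_j(t(g))$ for $j\leq n$. Eliminating $\omega$ gives, for $g\in\Gamma_1$,
\[
\xi_g=\Xi(t(g)),\qquad
\Xi_j=\eta_j\,\eta_n^{-(p^j-1)/(p^n-1)}-u_j\in(t_1,\ldots,t_r)A[[t_1,\ldots,t_r]].
\]
Let $S_n$ be the Sylow pro-$p$ subgroup of $\Sstab_n$. The reductions of the $t_i$ modulo $\m$ identify $S_n$ with $\prod_{i\geq1}k$, and $\Gamma_\ell$ is the locus where the coordinates with $i<n\ell$ vanish. Call a monomial \emph{reduced} if its exponents are below $p^n$. The reduced monomials form a basis of the continuous functions $S_n\to k$.

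We also need the bound
\begin{equation}\label{eq:rate}
v(\xi_g)\geq q^\ell\qquad(g\in\Gamma_\ell).
\end{equation}
The series $[p]_G$ involves only powers of $X^q$. So if an endomorphism $\alpha$ lifts modulo an ideal, then $p\alpha$ lifts modulo the $q$th Frobenius power of that ideal. Therefore $1+p^\ell\alpha$ lifts modulo $\m^{q^\ell}$, which is \eqref{eq:rate}.

\subsection{The inequality}

Let $K$ be a complete discretely valued field with a uniformizer $\varpi$ of valuation $1$. Fix a local homomorphism $A\to\cO_K$ under which $u_h$ does not map to zero.

\begin{theorem}[Remez inequality]\label{thm:remez}
For each $\delta>0$ there is a constant $C$ with the following property. Let $\ell,Q\geq1$ and $\Phi=\sum\Phi_IT^I\in\cO_K[[T]]$. If $v(\Phi(\xi_g))\geq Q$ for all $g\in\Gamma_\ell$, then
\[
v(\Phi_I)\geq(1-\delta)Q-Cq^\ell|I|\qquad\text{for all }I .
\]
\end{theorem}

The proof uses two lemmas.

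\begin{lemma}[Division]\label{lem:division}
Let $P\in\cO_K[t_1,t_2,\ldots]$ and $Q\in\mathbf N$. Then $P\equiv P_{\mathrm{red}}+\varpi^QP'$ modulo $\mathfrak a$, where $P_{\mathrm{red}}$ is a combination of reduced monomials and both $P_{\mathrm{red}}$ and $P'$ are integral of weight at most $\wt P+p^nQ$.
\end{lemma}

\begin{proof}
Division by the polynomials $t_i^{p^n}-t_i$ gives $P=P_0+\sum B_i(t_i^{p^n}-t_i)$, with $P_0$ reduced, $\wt P_0\leq\wt P$ and $\wt B_i\leq\wt P-p^n(p^i-1)$. By \eqref{eq:Ri},
\[
P-P_0-\sum B_iR_i=\varpi P_1,\qquad \wt P_1\leq\wt P+p^n .
\]
Repeat with $P_1$, and stop after $Q$ steps.
\end{proof}

\begin{lemma}[Isomorphisms with large radius]\label{lem:iso}
There is a constant $C_0$ such that, for $j\geq1$ and $T\in\overline K^r$ with $v(T)\geq C_0q^j$, the ideal $\mathfrak a$ has a zero $\tau=(\tau_i)_{i\geq1}$ over $\overline K$ satisfying
\[
v(\tau_i)\geq2-p^{i-nj},\qquad \Xi(\tau)=T .
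\]
\end{lemma}

This is proved in Appendix \ref{app:iso}.

\begin{proof}[Proof of Theorem \ref{thm:remez}]
We may take $Q$ to be an integer. Let $Q'$ be the least power of $p$ with $Q'\geq Q$. Truncate $\Phi(\Xi)$ below total degree $Q$ and put
\begin{equation}\label{eq:cutoff}
P=\Phi(\Xi)_{<Q}\cdot\prod_{1\leq i<n\ell}\bigl(1-t_i^{p^n-1}\bigr)^{Q'} .
\end{equation}
Modulo $\varpi^Q$, the value $P(t(g))$ equals $\Phi(\xi_g)$ on $\Gamma_\ell$ and equals $0$ on the rest of $S_n$. So $P$ vanishes modulo $\varpi^Q$ on all of $S_n$, and $\varpi^Q$ divides $P_{\mathrm{red}}$. Lemma \ref{lem:division} now gives an integral polynomial $P''$ with
\[
P\equiv\varpi^QP''\pmod{\mathfrak a},\qquad \wt P''\leq3p^{n+1+n\ell}Q .
\]

Choose $j_0$ with $3p^{n+1-nj_0}\leq\delta$ and put $j=\ell+j_0$. Take $T$ and $\tau$ as in Lemma \ref{lem:iso}. Since $v(\tau_i)\geq-p^{-nj}\wt t_i$, we get $v(P(\tau))\geq(1-\delta)Q$. Since $v(\tau_i)\geq1$ for $i\leq n\ell$, we have $P(\tau)\equiv\Phi(T)$ modulo $\varpi^Q$. Thus $v(\Phi(T))\geq(1-\delta)Q$ on the polydisc $v(T)\geq C_0q^{j_0}q^\ell$. The Cauchy inequalities finish the proof.
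\end{proof}

\begin{remark}\label{rem:chai}
Letting $Q\to\infty$ shows that a series vanishing on an orbit is zero. A prime of $A$ avoiding $u_h$ lies in the kernel of some map $A\to\cO_K$ as above \cite[Lemma 2.1]{Ma}. If it is stable under an open subgroup, it is therefore zero. This recovers Chai's conjecture on the special fiber.
\end{remark}

\section{Taylor expansions along the stabilizer group}

\subsection{Conventions}

From now on $L$ is a finite separable extension of $L_0$, with the extended valuation, and $\varpi=u_h$. Theorem \ref{thm:remez} applies to $L$, since rescaling the valuation only changes $C$.

The tuple $u$ is a $p$-basis of $L$. On $L_0$ we have $v(\partial^If)\geq v(f)-|I|$. The homomorphism $f\mapsto f(u+T)$ extends uniquely to $L$, and its values are convergent by the implicit function theorem. Hence there is an integer $\rho\geq1$ with
\[
v(\partial^If)\geq v(f)-\rho|I|\qquad(f\in L).
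\]
We enlarge $\rho$ whenever convenient. For $q^\ell>\rho$, the formula $gf=f(u+\xi_g)$ extends the action of $\Gamma_\ell$ to $L$. We will use the identities
\begin{equation}\label{eq:xi}
\xi_{gg'}=\xi_g+g\xi_{g'},\qquad
\gamma(\xi_{\gamma^{-1}g\gamma})=\sum_{I\neq0}\xi_g^I\,\partial^I(\gamma u).
\end{equation}
Recall also that $[\Gamma_\ell,\Gamma_j]\subset\Gamma_{\ell+j}$ and that $g\mapsto g^p$ maps $\Gamma_\ell$ onto $\Gamma_{\ell+1}$ for $\ell\geq2$.

A \emph{representation} is a finite-dimensional $L$-space with a continuous semilinear action of some $\Gamma=\Gamma_{\ell_0}$. We allow ourselves to shrink $\Gamma$. After choosing a basis we write $c(g)$ for the matrix of $g$, and we arrange that $v(c(g)-1)>0$. The action is then isometric. For an operator $\theta$ put $v(\theta)=\inf_x(v(\theta x)-v(x))$. Since $g^p-1=(g-1)^p$,
\begin{equation}\label{eq:holder}
b_\ell:=\inf_{g\in\Gamma_\ell}v(g-1)\quad\text{satisfies}\quad b_{\ell+1}\geq pb_\ell>0 .
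\end{equation}

\begin{definition}
A function on $\Gamma$ is \emph{analytic} if it equals $\Phi(\xi_g)$ near $1$ for a power series $\Phi$ over $L$ with positive radius of convergence. It is \emph{$\varphi$-analytic} if its $p^m$th power is analytic for some $m$. A representation has one of these properties if the entries of $c$ do. A vector $x$ has it if the coordinates of $g\mapsto gx$ do.
\end{definition}

These notions do not depend on the basis. Both classes of representations are closed under subquotients, tensor products and duals. A representation is $\varphi$-analytic if and only if its Frobenius pullback is. The same holds for a finite separable extension of scalars, as one sees by projecting coefficients.

By \eqref{eq:xi}, the analytic vectors of $V$ form a subrepresentation. So do the $\varphi$-analytic vectors; we denote this subrepresentation by $V^\dagger$. If $N$ is $\varphi$-analytic, its matrix is invertible over the ring of $\varphi$-analytic functions, and therefore
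\begin{equation}\label{eq:dagger-tensor}
(V\otimes N)^\dagger=V^\dagger\otimes N .
\end{equation}

\subsection{Smooth functions}

Let $\Omega$ be a completed algebraic closure of $L$. Let $B$ be either $\Omega$ or the Banach algebra of bounded $L$-valued functions on a set. The second case covers vectors, and it will also give uniformity in families. For a bounded function $\phi:\Gamma^s\to B$ define
\[
\nu(\phi)=\liminf_{\ell\to\infty}\ q^{-\ell}\inf_{\Gamma_\ell^s}v(\phi)\in[0,\infty].
\]
Let $\cF_s(B)$ be the Hausdorff completion of the ring of such functions with respect to $\nu$. By \eqref{eq:rate}, substitution of $\xi_{g_1},\ldots,\xi_{g_s}$ defines a homomorphism from the ring of formal series in $s$ blocks of $r$ variables over $B$ to $\cF_s(B)$.

\begin{lemma}\label{lem:unique}
This homomorphism is injective and has closed image.
\end{lemma}

\begin{proof}
It suffices to show the following: given $I$, every polynomial $P$ with $\nu(P(\xi))$ larger than a bound depending only on $I$ has $P_I=0$. Coordinates reduce us to $B=L$; for $B=\Omega$, use a basis of the span of the coefficients. We may assume that $P$ is integral.

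Let $s=1$ and $\nu(P(\xi))>J$. Theorem \ref{thm:remez} with $\delta=1/2$ gives $v(P_I)\geq(J/2-C|I|)q^\ell$ for all large $\ell$. Hence $P_I=0$ if $J>2C|I|$. For general $s$, apply the same estimate to one block of variables at a time.
\end{proof}

We call $\phi$ \emph{smooth} if its class lies in this image, and we call the corresponding series its Taylor series. Equivalently, $\phi$ is a $\nu$-limit of polynomials in $\xi$. Sums, products and $\nu$-limits of smooth functions are smooth. An $L$-valued function that is smooth over $\Omega$ is smooth over $L$, again by projection of coefficients. A representation is smooth if its matrix is.

In the rest of this section $B$ is an algebra of bounded $L$-valued functions.

\begin{lemma}[Approximation at each level]\label{lem:criterion}
Let $\phi:\Gamma\to B$ be bounded. Suppose that for every integer $J$ and all large $\ell$ there is a polynomial $P_\ell\in B[T]$, with coefficients of valuation at least $-2Jq^\ell$, such that $v(\phi(g)-P_\ell(\xi_g))\geq Jq^\ell$ on $\Gamma_\ell$. Then $\phi$ is smooth.
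\end{lemma}

\begin{proof}
Let $C$ be an integer for which Theorem \ref{thm:remez} holds with $\delta=1/(4q+2)$. Given $a\geq1$, take $J=4Cqa$. Apply the theorem on $\Gamma_{\ell+1}$ to $\varpi^{2Jq^{\ell+1}}(P_{\ell+1}-P_\ell)$, with $Q=(2q+1)Jq^\ell$. For $|I|<a$ this gives
\[
v(P_{\ell+1,I}-P_{\ell,I})\geq Jq^\ell/2-Cq^{\ell+1}|I|\geq Jq^\ell/4 .
\]
So the parts of degree below $a$ converge to a polynomial $\Phi$, with error of valuation at least $Jq^\ell/4$.

Fix $i$ with $q^i\geq12Cq$. On $\Gamma_{\ell+i}$, the remaining terms of $P_\ell$ have valuation at least $aq^{\ell+i}-2Jq^\ell\geq Jq^\ell$. Hence $\nu(\phi-\Phi(\xi))\geq J/(4q^i)$, and this tends to infinity with $a$.
\end{proof}

\begin{lemma}[Symmetry]\label{lem:symmetry}
For $g\in\Gamma$ let $H_g\in B[[T]]$ satisfy $v(H_{g,I})\geq-\rho|I|$. Suppose that, for some $\epsilon>0$ and all large $\ell$ and $j$,
\[
v\bigl(H_g(\xi_\gamma)-H_\gamma(\xi_g)\bigr)\geq\epsilon q^{\ell+j}\qquad(g\in\Gamma_\ell,\ \gamma\in\Gamma_j).
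\]
Then each coefficient $g\mapsto H_{g,I}$ is smooth.
\end{lemma}

\begin{proof}
Fix $I$ and $J$. Choose a large $j$ with $\epsilon q^j\geq2J$ and $q^j\geq2\rho$. Put $Q=2Jq^\ell$, with $\ell$ large, and $\mathcal P=\cO_L[[T/\varpi^\rho]]$.

Suppose that $\Phi\in\mathcal P$ and $v(\Phi(\xi_\gamma))\geq Q$ on $\Gamma_j$. The terms of degree at least $Q/\rho$ have valuation at least $Q$ there, so we may discard them. The remaining coefficients have valuation at least $-Q$. Multiply by $\varpi^Q$ and apply Theorem \ref{thm:remez} with $\delta=1/8$. The result is
\[
v(\Phi_I)\geq3Q/4-Cq^j|I|\geq Q/2 .
\]
Thus $\Phi(\xi)\mapsto\Phi_I$ is well defined on the image of $\mathcal P$ in $\operatorname{Map}(\Gamma_j,\cO_L/\varpi^Q)$, if its values are taken modulo $\varpi^{Q/2}$. The ring $\cO_L/\varpi^Q$ is self-injective, so this map extends to a linear map
\[
\mu:\operatorname{Map}(\Gamma_j,\cO_L/\varpi^Q)\longrightarrow\varpi^{-Q/2}\cO_L/\varpi^{Q/2}\cO_L .
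\]
Apply $\mu$ in the variable $\gamma$, in each coordinate of $B$. For $g\in\Gamma_\ell$ we obtain
\[
H_{g,I}\equiv\sum_K(\xi_g/\varpi^\rho)^K\,\mu\bigl(\gamma\mapsto\varpi^{\rho|K|}H_{\gamma,K}\bigr)\pmod{\varpi^{Q/2}} .
\]
Only the terms with $|K|<4J$ contribute. The right side is therefore a polynomial in $\xi_g$ whose coefficients have valuation at least $-Q$. Lemma \ref{lem:criterion} applies.
\end{proof}

\subsection{The formal group and additive cocycles}

\begin{proposition}\label{prop:formal-group}
The functions $g\mapsto\partial^I\xi_g$ are smooth. The function $\xi_{gg'}$ is smooth on $\Gamma^2$, and its Taylor series is the law of a $p$-divisible formal group $\cH$ over $L$. Moreover there is $m_0$ with the following property: if $g\mapsto\phi(g^p)$ is smooth, then $\phi^{p^{m_0}}$ is smooth.
\end{proposition}

\begin{proof}
Take $H_g=\sum_{I\neq0}T^I\partial^I\xi_g$. Then $H_g(\xi_\gamma)-H_\gamma(\xi_g)=\xi_{\gamma g}-\xi_{g\gamma}$, which has valuation at least $q^{\ell+j}$. Lemma \ref{lem:symmetry} gives the first assertion. It follows that $\xi_{gg'}=\xi_g+\sum\xi_g^I\partial^I\xi_{g'}$ is smooth. By Lemma \ref{lem:unique}, its Taylor series is associative and unital. It is commutative because $\nu(\xi_{gg'}-\xi_{g'g})=\infty$.

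The Taylor series of $\xi_{g^p}$ is $[p]_{\cH}$. If $\Phi\circ[p]_{\cH}=0$, then $\Phi(\xi)=0$ in $\cF_1(L)$, since the $p$th power map takes $\Gamma_\ell$ onto $\Gamma_{\ell+1}$. Hence $\Phi=0$. So $[p]_{\cH}$ is an epimorphism between smooth formal groups of equal dimension, and is an isogeny. Its kernel is killed by some power $m_0$ of Frobenius. Each $T_i^{p^{m_0}}$ is then a power series in $[p]_{\cH}(T)$. Thus $\phi(g^p)^{p^{m_0}}$ is a $\nu$-limit of polynomials in $\xi_{g^p}$, which gives the last assertion.
\end{proof}

The group $\cH$ plays the role of the extension group of \cite{Ma}.

\begin{proposition}[Additive cocycles]\label{prop:additive}
Fix $d$, $\rho$ and $\Gamma=\Gamma_{\ell_0}$ with $q^{\ell_0}\geq2\rho$. Let $\Gamma$ act on $N=L^d$ by \eqref{eq:taylor}, where $v(\nabla^I)\geq-\rho|I|$. Let $f:\Gamma\to N$ be a continuous cocycle.
\begin{enumerate}[label=(\roman*)]
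\item The function $f^{(p^{m_0})}$ is smooth.
\item If $f$ is smooth, its linear Taylor coefficients have valuation at least $\inf_\Gamma v(f)-C$, where $C$ is independent of $N$ and $f$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider all triples $(N,f,a)$, where $a\in L^\times$ and $v(af)\geq0$. Treat the functions $af$ as a single $B$-valued function $\phi$, and put
\[
H_g=\Bigl(a\sum_{I\neq0}T^I\nabla^If(g)\Bigr)_{(N,f,a)} .
\]
The identity $f(g^p)=(g-1)^{p-1}f(g)$ gives $v(\phi)\geq q^\ell-\rho$ on $\Gamma_{\ell+1}$. Moreover
\[
H_g(\xi_\gamma)-H_\gamma(\xi_g)=\phi(\gamma g)-\phi(g\gamma),
\]
and this has the same valuation as the value of $\phi$ at a commutator in $\Gamma_{\ell+j}$. By Lemma \ref{lem:symmetry}, the coefficients of $H_g$ are smooth. Since $pf=0$,
\[
\phi(g^p)=\Bigl(a\sum_{i=1}^{p-1}(g^i-1)f(g)\Bigr)_{(N,f,a)}=\sum_{i=1}^{p-1}H_g(\xi_{g^i})
\]
is smooth. So $\phi^{p^{m_0}}$ is smooth, which proves (i).

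The coefficient of $T_i^{p^{m_0}}$ in its Taylor series belongs to $B$, so it is bounded over all triples. When $f$ is smooth, the corresponding coordinate is the $p^{m_0}$th power of a linear coefficient of $af$. This proves (ii).
\end{proof}

\section{Frobenius descent and convergence}

\begin{lemma}\label{lem:strat}
Let $V$ be smooth, and let $\sum T^I\nabla^Ix$ be the Taylor series of $g\mapsto gx$. Then $\nabla$ is a stratification. This construction identifies analytic representations, up to shrinking $\Gamma$, with convergent stratified modules.
\end{lemma}

\begin{proof}
The Leibniz rule follows from semilinearity and Lemma \ref{lem:unique}. Put $g''=gg'$, so that $g\xi_{g'}=\xi_{g''}-\xi_g$. Expanding $g''x=g(g'x)$ as a function of $(g,g'')$ gives
\[
\sum_I(T'')^I\nabla^Ix=\sum_{I,K}(T''-T)^KT^I\,\nabla^I\nabla^Kx .
\]
This is the composition law for the $\nabla^I$. Read backwards, the same calculation shows that a convergent stratification defines an action by \eqref{eq:taylor}. Uniqueness of Taylor series gives the statement for morphisms.
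\end{proof}

For a smooth $V$ put
\[
V^{(j)}=\{x\in V:\nabla^Ix=0\text{ unless }I\in p^j\mathbf N^r\}.
\]
This subspace is stable under all of $\Gamma$, by \eqref{eq:xi}. Cartier descent \cite[Theorem 5.1]{Katz} shows that $V^{(j)}$ is an $L^{p^j}$-form of $V$, and that
\begin{equation}\label{eq:projector}
\sum_{I\in\{0,\ldots,p-1\}^r}(-u)^{p^jI}\nabla^{p^jI}
\end{equation}
projects $V^{(j)}$ onto $V^{(j+1)}$.

Say that $V$ has \emph{almost invariant vectors} for $\Gamma$ if, for every $Q$, some $x\neq0$ satisfies $v(gx-x)\geq v(x)+Q$ for all $g\in\Gamma$.

\begin{lemma}\label{lem:almost}
A nonzero smooth representation has almost invariant vectors. A representation with almost invariant vectors for some open subgroup has a nonzero analytic vector.
\end{lemma}

\begin{proof}
Let $V$ be smooth of dimension $d$, and write $v(L^\times)=e^{-1}\mathbf Z$. The valuations of the nonzero elements of $V^{(j)}$ lie in at most $d$ cosets of $p^je^{-1}\mathbf Z$. So some value $a$ is followed by a gap of length at least $p^j/(de)$. The pro-$p$ group $\Gamma$ has a nonzero fixed vector in the discrete $\mathbf F_p$-space
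\[
\{x\in V^{(j)}:v(x)\geq a\}/\{x\in V^{(j)}:v(x)>a\}.
\]
A lift $x$ satisfies $v(gx-x)\geq v(x)+p^j/(de)$. This proves the first assertion.

For the second, shrink $\Gamma$ so that $v(\xi_g)>\rho$. Let $M$ be the unit ball of $V$. Let $M_Q$ be the set of $x\in M$ for which some $\Phi\in M[[T/\varpi^\rho]]$ satisfies
\[
gx\equiv\Phi(\xi_g)\pmod{\varpi^QM}\qquad(g\in\Gamma).
\]
For $a\in L^\times$ the series $a(u+T)/a$ lies in $\cO_L[[T/\varpi^\rho]]$. Hence $M_Q$ is an $\cO_L$-submodule, and it contains a primitive multiple of a sufficiently invariant vector. A decreasing sequence of submodules of $M$ with zero intersection eventually lies in $\m_LM$, by Chevalley's lemma. So there is a nonzero $x\in\bigcap M_Q$.

For this $x$, the admissible series $\Phi$ form a decreasing sequence of closed cosets in $M[[T/\varpi^\rho]]$. That module is linearly compact for the product topology, so the cosets have a common element. Thus $x$ is analytic.
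\end{proof}

\begin{proposition}\label{prop:extension}
An extension of two $\varphi$-analytic representations is $\varphi$-analytic. Every smooth representation is $\varphi$-analytic.
\end{proposition}

\begin{proof}
The second assertion follows from the first and Lemma \ref{lem:almost}, by induction on the dimension.

For the first, a Frobenius pullback makes the subobject $V'$ and the quotient $V''$ analytic. The extension is given by a cocycle $f$ with values in the analytic representation $N=\Hom(V'',V')$. After another pullback, $f$ is smooth by Proposition \ref{prop:additive}. We show that it is then analytic.

Form the smooth representation $W=N\oplus Le_0$ with $ge_0=e_0+f(g)$. Choose $\rho$ with $v(\nabla^I)\geq-\rho|I|$ on $N$. Fix $\Gamma=\Gamma_{\ell_0}$ such that $q^{\ell_0}\geq2\rho+2$, the action on $W$ is isometric, and \eqref{eq:taylor} holds on $N$. Define $e_{j+1}\in W^{(j+1)}$ by applying \eqref{eq:projector} to $e_j$. Then $e_j-e_0\in N$, and $f_j(g)=(g-1)e_j$ is a cocycle with values in $N^{(j)}$. It satisfies $v(f_j)\geq v(e_j)$.

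Make $N^{(j)}$ an $L$-space through $a\mapsto a^{p^j}$. Give it the valuation $p^{-j}v$ and the operators $\nabla^{p^jI}$. It then satisfies \eqref{eq:taylor} with the same constant $\rho$. It has an orthogonal basis with valuations in $[0,1)$, and in these coordinates the constant $\rho+1$ works. The cocycle $f_j$ is smooth, with linear coefficients $\nabla^{p^jI}e_j$, $|I|=1$. Proposition \ref{prop:additive}(ii) therefore gives
\[
v(\nabla^{p^jI}e_j)\geq v(e_j)-Cp^j\qquad(|I|=1),
\]
with $C$ independent of $j$.

Every term of $e_{j+1}-e_j$ is an integral multiple of $\nabla^{p^jK}$ applied to one of these elements of $N$, with $|K|<pr$. After enlarging $C$ we get $v(e_{j+1})\geq v(e_j)-Cp^j$, and hence $v(e_j)\geq-Cp^j$. Given $I\neq0$, choose $j$ with $|I|<p^j\leq p|I|$. Then $\nabla^Ie_j=0$, so
\[
v(\nabla^Ie_0)=v\bigl(\nabla^I(e_0-e_j)\bigr)\geq-(Cp+\rho)|I| .
\]
Thus the Taylor series of $f$ converges.

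Finally, the continuous function $ge_0-\sum\xi_g^I\nabla^Ie_0$ does not change when $e_0$ is replaced by $e_j$, because $N$ is analytic. So its values lie in $\bigcap_jN^{(j)}$. This space of horizontal vectors has finite dimension over $\bigcap_jL^{p^j}$. That field is finite, since the residue field of $L$ is finitely generated over $k$. The function therefore vanishes near $1$.
\end{proof}

It follows that $V/V^\dagger$ has no nonzero analytic vector, and hence no almost invariant vectors. In quantitative terms, for each $V$ and each large $j$ there is $C$ such that, for all $x\in V$,
\begin{equation}\label{eq:gap}
v(\gamma x-x)\geq Q\text{ for all }\gamma\in\Gamma_j
\quad\Longrightarrow\quad v(x\bmod V^\dagger)\geq Q-C .
\end{equation}

\section{Rank one and the Fargues--Fontaine curve}\label{sec:rank-one}

\subsection{A vanishing statement}

Let $X$ be the Fargues--Fontaine curve of $\Omega$; our reference is \cite[Chapter II]{FS}. The sections of $\cE=\cO(1/n)$ form the universal cover $\widetilde H_n$. We have $D\otimes_{\Qp}\cO_X=\sEnd(\cE)$ and $H^0(X,\cO(1))=1+\m_\Omega$.

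Let $\mathbb T\simeq\Zp^r$ be the Tate module of the universal deformation at the point $A\to\cO_\Omega$. Its inclusion in the universal cover gives an exact sequence \cite[Proposition 4.8]{Ma}
\begin{equation}\label{eq:FF}
0\longrightarrow\cT=\mathbb T\otimes\cO_X\longrightarrow\cE\xrightarrow{\ \pi\ }\cQ\simeq\cO(1/h)\longrightarrow0 .
\end{equation}
The same construction applies over any perfectoid base on which $u_h$ is invertible.

Let $\widetilde\Gamma$ be the group of pairs $(\gamma,\sigma)$, where $\gamma\in\Gamma$ and $\sigma$ is a continuous automorphism of $\Omega$ extending the action of $\gamma$ on $L$. It acts on $X$ and on \eqref{eq:FF}.

\begin{proposition}\label{prop:vanishing}
If $\mathcal W$ is one of $\sHom(\cT,\cQ)$, $\sEnd(\cT)$, $\sEnd(\cQ)$, $\sHom(\cQ,\cT)$, then $H^0(X,\mathcal W(1))^{\widetilde\Gamma}=0$.
\end{proposition}

\begin{proof}
Let $s$ be an invariant section. Galois invariance makes it a section over $\operatorname{Spd}L$. Let $\mathbb D$ be the polydisc $\{u+T:v(T)\geq\rho+1\}$ in the stratum over $\Omega$. It is stable under $\Gamma_\ell$ for large $\ell$, and $f\mapsto f(u+T)$ defines an equivariant map $\mathbb D\to\operatorname{Spd}L$. We pull $s$ back to $\mathbb D$.

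\emph{The two towers.} Let $\mathcal M$ be the diamond over $\Omega$ of exact sequences
\[
0\to\cO^r\to\cO(1/n)\to\cO(1/h)\to0 .
\]
Put $\mathcal K=\mathrm{GL}_r(\Zp)\times\operatorname{Aut}\cO(1/h)$. Let $\mathbb D_\infty\to\mathbb D$ be the $\mathcal K$-torsor of trivializations of the Tate module and of $\cQ$. We claim that $\mathbb D_\infty$ is open in $\mathcal M$.

Weinstein proves \cite[\S2]{Weinstein} that the formal Lubin--Tate space with infinite Drinfeld level is the fiber product of $\widetilde H_n^{\,n}$ with the corresponding space of height one, along the determinant map. On perfect rings of characteristic $p$, the locus where the last $h$ basis vectors vanish is therefore $\widetilde H_n^{\,r}$. Where $u_h$ is invertible, such a Drinfeld basis is the same as a basis of the \'etale Tate module. So the torsor of these bases is open in $\widetilde H_n^{\,r}$, which proves the claim.

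The extension class makes $\mathcal M$ a $D^\times$-torsor over the open subset of $\mathcal N=\mathcal{BC}(\cO(-1/h)[1])^r$ where the extension is semistable \cite[Theorem II.2.19]{FS}. Hence $\mathbb D_\infty/\Gamma_\ell\to\mathcal N$ is \'etale. Choose an untilt $\Omega^\sharp$ of characteristic zero. A modification $0\to\cO(-1/h)\to\cO^h\to\Omega^\sharp\to0$ presents $\mathcal N$ as $\mathbf A^r_{\Omega^\sharp}/\Qp^{hr}$. So each $\Omega$-point of $\mathbb D_\infty/\Gamma_\ell$ has an open neighborhood that is the image of a polydisc $Z$ over $\Omega^\sharp$.

\emph{Local constancy.} On $\mathbb D_\infty$ the bundle $\mathcal W(1)$ becomes a constant bundle $\mathcal V$. Thus $s$ is a $\mathcal K$-equivariant map $\mathbb D_\infty/\Gamma_\ell\to\mathcal{BC}(\mathcal V)$. Completion at $\Omega^\sharp$ embeds $\mathcal{BC}(\mathcal V)$ in a sum of copies of $\mathbb B_{\mathrm{dR}}^+$. By the Poincar\'e lemma \cite[Corollary 6.13]{Scholze}, the sections of $\mathbb B^+_{\mathrm{dR}}$ on a polydisc $Z$ are constant. Hence $s$ is constant near any $\Omega$-point above $T=0$. Its value there is the original section, which is consequently fixed by an open subgroup of $\mathcal K$.

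The scalars of $\mathrm{GL}_r(\Zp)$ act with weight $\pm1$ on the two $\sHom$ bundles, so $s=0$ in those cases.

\emph{The scalar case.} In the other two cases $s$ commutes with an open subgroup of the automorphism group, so it is a scalar $1+a\in1+\m_\Omega$. By the theorem of Ax \cite{Ax}, $a$ lies in the completed perfection of $L$. Write $L=\kappa((z))$ with $\kappa\supset k$, and $a=\sum a_ez^e$ with $e\in\mathbf Z[1/p]_{>0}$.

For small $Y\in\Omega$, the $\kappa$-embedding $z\mapsto z(1+Y)$ comes from a point of $\mathbb D$ near $T=0$. Hence $\sum a_ez^e(1+Y)^e$ is constant on a disc about $Y=0$. Suppose that $a\neq0$, with least exponent $e_0$. The coefficient of $Y^{e_0}$ in this function has leading term $a_{e_0}z^{e_0}$, a contradiction.
\end{proof}

Let $\cX$ be the group of continuous homomorphisms $\chi:\cO_D\to1+\m_\Omega$. A pair $(\gamma,\sigma)$ sends $\chi$ to $\alpha\mapsto\sigma\chi(\gamma^{-1}\alpha\gamma)$. When $h=1$, each $y\in\mathbb T[1/p]$ gives a character $\chi_y(\alpha)=\pi(\alpha y)$.

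\begin{lemma}\label{lem:characters}
The group $\cX$ has no nontrivial $\widetilde\Gamma$-invariant element. If $h=1$, neither does $\cX/\{\chi_y:y\in\mathbb T[1/p]\}$.
\end{lemma}

\begin{proof}
We have $\cX=H^0(X,\sEnd(\cE)^\vee(1))$. The sequence \eqref{eq:FF} filters this bundle with the four graded pieces of Proposition \ref{prop:vanishing}. For $h=1$ the first step of the filtration is $\sHom(\cQ,\cT)(1)\simeq\cT$, whose sections are the $\chi_y$. Both assertions follow by left exactness.
\end{proof}

\subsection{One-dimensional representations}

Call $\psi\in\cF_1(\Omega)$ \emph{multiplicative} if $\nu(\psi-1)>0$ and $\psi(gg')=\psi(g)\psi(g')$ in $\cF_2(\Omega)$.

\begin{lemma}\label{lem:multiplicative}
If $h\geq2$, the only multiplicative element is $1$. If $h=1$, then $\chi\mapsto\chi\circ\log$ identifies $\cX$ with the multiplicative elements. In that case $\chi\circ\log$ lies in $\Omega[[T]]$ if and only if $\chi=\chi_y$ with $y\in\mathbb T$.
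\end{lemma}

\begin{proof}
The relation $\psi(g^p)=\psi(g)^p$ gives $q\,\nu(\psi-1)=p\,\nu(\psi-1)$. This settles $h\geq2$.

Let $h=1$. On $\Gamma_\ell$ we have $\log(gg')\equiv\log g+\log g'$ modulo $p^{2\ell-1}$, so $\chi\circ\log$ is multiplicative. It determines $\chi$, because $\nu(\chi\circ\log-1)=\inf v(\chi-1)$. Conversely, let $\psi$ be multiplicative, and choose functions $\psi_J$ with $\nu(\psi-\psi_J)>J$. For large $\ell$, the function
\[
\alpha\longmapsto\psi_J(\exp p^\ell\alpha)^{1/p^\ell},
\]
taken modulo elements of valuation at least $J/p$, is a homomorphism and is independent of $\ell$. These homomorphisms are compatible as $J$ grows. Their limit $\chi$ satisfies $\psi=\chi\circ\log$.

For the last assertion we use \cite[Proposition 4.4, Lemma 4.6 and Theorem 6.1]{Ma}. Given a basis $y_1,\ldots,y_r$ of $\mathbb T$, these results provide series $\Theta_i\in1+(T)\Omega[[T]]$, with invertible Jacobian matrix, such that
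\[
\Theta_i(\xi)=\chi_{y_i}\circ\log\quad\text{in }\cF_1(\Omega).
\]
In the notation used there, $\Theta_i=\Theta_{y_i}\circ\delta^{-1}$ and $H_1$ is identified with $\Gm$. The estimates there are stated at $g=\exp(p^\ell\alpha)$ for fixed $\alpha$. They are uniform in $\alpha$, since to precision $Jp^\ell$ both sides depend only on $\alpha$ modulo a fixed power of $p$.

By Lemma \ref{lem:unique}, the multiplicative elements of $\Omega[[T]]$ are the characters of $\cH_\Omega$. So the $\Theta_i$ define an isomorphism $\cH_\Omega\simeq\Gm^{\,r}$, and they form a $\Zp$-basis of the character group.
\end{proof}

\begin{proposition}\label{prop:rank-one}
Every one-dimensional representation is $\varphi$-analytic.
\end{proposition}

\begin{proof}
Let $c:\Gamma\to1+\m_L$ be the cocycle, and put $H_g(T)=c(g)(u+T)/c(g)$. Then
\begin{equation}\label{eq:rank-one}
c(\gamma g)=c(\gamma)c(g)H_g(\xi_\gamma),\qquad
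\gamma\bigl(c(\gamma^{-1}g\gamma)\bigr)=c(g)H_\gamma(\xi_g).
\end{equation}

We first show that $\nu(c-1)>0$. For $h=1$ this is \eqref{eq:holder}. Let $h\geq2$. On $\Gamma_\ell$, the first identity gives $v(c(g^p)-c(g)^p)\geq q^\ell-\rho$. Since $q>p$, the limit
\[
\chi(\alpha)=\lim_{\ell\to\infty}c(\exp p^\ell\alpha)^{1/p^\ell}
\]
exists uniformly, and $v\bigl(c(\exp p^\ell\alpha)-\chi(\alpha)^{p^\ell}\bigr)\geq(q^\ell-\rho)/p$. The elements $\exp(p^\ell\alpha)\exp(p^\ell\alpha')$ and $\exp(p^\ell(\alpha+\alpha'))$ agree modulo $\Gamma_{2\ell-1}$. So \eqref{eq:holder} and the first identity show that $\chi\in\cX$. The second identity shows that $\chi$ is $\widetilde\Gamma$-invariant. By Lemma \ref{lem:characters}, $\chi=1$, and hence $\nu(c-1)\geq1/p$.

Now $H_g(\xi_\gamma)/H_\gamma(\xi_g)=c(\gamma g)/c(g\gamma)$ is a translate of the value of $c$ at a commutator. Lemma \ref{lem:symmetry} therefore applies, and $c(gg')/(c(g)c(g'))$ is smooth. Its Taylor series is a symmetric $2$-cocycle on $\cH$ with values in $\Gm$. Over the algebraically closed field $\Omega$, every commutative extension of a $p$-divisible formal group by $\Gm$ splits. So there is $\Phi\in1+(T)\Omega[[T]]$ such that $\psi=c/\Phi(\xi)$ is multiplicative.

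If $h\geq2$, then $\psi=1$ and $c$ is smooth. If $h=1$, write $\psi=\chi\circ\log$. The group $\widetilde\Gamma$ acts on $\cF_1(\Omega)$ by $\phi(g)\mapsto\sigma\phi(\gamma^{-1}g\gamma)$. By \eqref{eq:xi} and \eqref{eq:rank-one}, it preserves $\Omega[[T]]$ and multiplies $c$ by elements of that ring. Lemma \ref{lem:multiplicative} shows that $\chi$ is invariant modulo the $\chi_y$. By Lemma \ref{lem:characters}, $\chi^{p^m}=\chi_y$ for some $m$ and some $y\in\mathbb T$. Hence $c^{p^m}$ is smooth. In both cases Proposition \ref{prop:extension} completes the proof.
\end{proof}

\section{Representations of arbitrary rank}

\begin{theorem}\label{thm:all}
Every representation over $L$ is $\varphi$-analytic.
\end{theorem}

\begin{proof}
Suppose not. Allowing $L$ to vary, choose a counterexample $V$ of least dimension $d$. It remains a counterexample after Frobenius pullback and after finite separable extension of scalars. By Proposition \ref{prop:extension}, each representation so obtained is irreducible under every open subgroup.

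\emph{The analytic endomorphisms.} The subspace $\cA=\End(V)^\dagger$ is a subalgebra. Replace $V$ by one of the representations just described for which $\dim\cA$ is maximal. Then $\cA$ commutes with any further such replacement. Every finite extension of $L$ embeds in a field reached by these replacements, so we may assume that $\cA$ modulo its radical is a product of matrix algebras.

The radical is stable and nilpotent, so it vanishes by irreducibility. An open subgroup fixes the central idempotents, so there is only one factor. Thus in a suitable basis
\[
V=L^a\otimes L^{d/a},\qquad \cA=M_a(L)\otimes1 .
\]
The matrix $c(g)$ normalizes $\cA$. Near $1$ we can therefore write
\[
c=c_0\cdot(c_1\otimes c_2),
\]
where $c_0$ is scalar and the upper left entries of $c_1$ and $c_2$ equal $1$. The entries of $c_1$ are ratios of matrix coefficients of $\cA$, so $c_1$ is $\varphi$-analytic. So is $\det c$, by Proposition \ref{prop:rank-one}.

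\emph{Differential operators.} Let $\cD_J=\bigoplus_{|I|<J}M_d(L)\partial^I$ be the space of differential operators of order below $J$ on $V$. It is a representation under conjugation. Its graded pieces for the order filtration are $\End(V)\otimes(\operatorname{Sym}^i\Omega^1_L)^\vee$. The module of differentials $\Omega^1_L$ is smooth by Proposition \ref{prop:formal-group}, hence $\varphi$-analytic. By \eqref{eq:dagger-tensor}, the top-order coefficients of any element of $\cD_J^\dagger$ lie in $\cA$.

Define $\pr:M_d(L)\to M_a(L)$ by $\pr(x\otimes y)=y_{11}x$, and apply it to each coefficient of an operator. It is injective on $\cA$, hence on $\cD_J^\dagger$. Choose an $L$-linear map $R$ in the opposite direction such that $R\circ\pr$ is the identity on $\cD_J^\dagger$.

An element $g\in\Gamma_\ell$ acts on $V$ as $c(g)\sum_I\xi_g^I\partial^I$. Its truncation $z_g\in\cD_J$ satisfies $v(g-z_g)\geq J(q^\ell-\rho)$. For $\gamma\in\Gamma_j$ we have $\gamma g\gamma^{-1}\in g\Gamma_{\ell+j}$, and so
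\[
v(\gamma z_g\gamma^{-1}-z_g)\geq\min\{J(q^\ell-\rho),\,b_{\ell+j}\}.
\]
By \eqref{eq:gap}, $z_g$ is this close to $\cD_J^\dagger$, up to a constant. It is therefore equally close to $R(\pr z_g)$. Compare the coefficients of order zero, using $\pr c=c_0c_1$. We obtain linear maps $R_I:M_a(L)\to M_d(L)$, depending only on $J$, such that
\begin{equation}\label{eq:approx}
v\Bigl(c(g)-c_0(g)\sum_{|I|<J}\xi_g^I\,R_I(c_1(g))\Bigr)\geq\min\{Jq^\ell,\,b_{\ell+j}\}-C_{J,j}
\qquad(g\in\Gamma_\ell).
\end{equation}

\emph{The rate of continuity.} Take $J=1$, for which $R_0(x)=x\otimes1$, and take a large $j$ with $p^j\geq2d$. Choose $0<\epsilon<1$ smaller than $\nu(c_1-1)$ and $\nu(\det c-1)$. By \eqref{eq:approx} and \eqref{eq:holder}, both $c-c_0$ and $\det c-1$ have valuation at least
\[
w_\ell=\min\{\epsilon q^\ell,\,p^jb_\ell\}-C
\]
on $\Gamma_\ell$, for large $\ell$. Hence $v(c_0^d-1)\geq w_\ell$. Since $c_0$ is a principal unit, $v(c_0-1)\geq w_\ell/d$. It follows that $b_\ell\geq w_\ell/d$. Because $b_\ell\to\infty$ and $p^j\geq2d$, the minimum defining $w_\ell$ is eventually attained at its first term. Thus $\liminf b_\ell/q^\ell>0$.

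\emph{Conclusion.} For any $J$ we can now choose $j$ with $b_{\ell+j}\geq Jq^\ell$ for all large $\ell$. Then \eqref{eq:approx} shows that $c/c_0$ is a $\nu$-limit of polynomials in $\xi$ and the entries of $c_1$. Choose $m$ such that $c_1^{(p^m)}$ is analytic. Then $(c/c_0)^{(p^m)}$ is smooth, and so is $\varphi^{m*}\End(V)$. By Proposition \ref{prop:extension}, $\cA=\End(V)$.

Hence $c=c_0c_1$, and $c_0^d=\det c/\det c_1$ is $\varphi$-analytic. We may extract $p$-power roots by the definition of this property, and prime-to-$p$ roots by the binomial series. So $c_0$ is $\varphi$-analytic, and then so is $c$. This contradicts the choice of $V$.
\end{proof}

\section{Overconvergence and the filtration theorem}

\subsection{Matrix coefficients over $A$}

\begin{proposition}\label{prop:integral}
Part (2) of Theorem \ref{thm:main} holds.
\end{proposition}

\begin{proof}
Embed $M$ in $A^d$ with torsion cokernel, and apply Theorem \ref{thm:all} to $M\otimes_AL_0$. It gives $v(gx-x)\geq\epsilon q^\ell$ for $x\in M$ and $g\in\Gamma_\ell$, with $\ell$ large. The Artin--Rees lemma yields the first assertion, with a smaller $\epsilon$.

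For the second, choose $m$, $\rho$ and $\ell$ with $q^\ell\geq2\rho$ such that $x^\vee(gx)^{p^m}=\Phi(\xi_g)$ on $\Gamma_\ell$, where $\Phi\in\cO_{L_0}[[T/\varpi^\rho]]$. Extend this function by zero to a function $\phi$ on $S_n$. The reduced monomials are a topological basis of the continuous functions on $S_n$, both over $A$ and over $\cO_{L_0}$. Write $\phi=\sum a_Et^E$ with $a_E\in A$.

Given $Q$, discard the terms of $\Phi$ of degree at least $Q/\rho$ and multiply by $\varpi^Q$. The result is integral. Form the polynomial \eqref{eq:cutoff} for it with $2Q$ in place of $Q$, and apply Lemma \ref{lem:division}. This gives a combination of reduced monomials of weight at most $CQ$ that agrees with $\varpi^Q\phi$ modulo $\varpi^{2Q}$. The constant $C$ is independent of $Q$. Hence $a_E\in\m^Q$ whenever $\wt t^E>CQ$.
\end{proof}

\subsection{Coheight one}

Let $h=n-1\geq2$ and $L=L_0=k((u))$. Then $gu/u=\omega(g)^{q-1}$, so $L(q-1)\simeq L$.

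\begin{lemma}\label{lem:root-filtration}
As a representation of $\Gamma_1$ over $L$, the field $L^{1/p}$ is a successive extension of representations $L(\lambda)$ with $\lambda\in\Zp$.
\end{lemma}

\begin{proof}
Let $\partial$ be differentiation with respect to $u^{1/p}$. On $L^{1/p}$, the operator $g-1$ has valuation $b(g)=(v(\xi_g)-1)/p$. It differs from $\xi_g^{1/p}\partial$ by an operator of valuation at least $2b(g)$.

Choose $g_\ell\in\Gamma_\ell$ at which $b$ takes its minimum $b_\ell$, and put $a_\ell=\lfloor b_\ell\rfloor$. By \eqref{eq:rate} and $q>p$, there is a subsequence along which $b_{\ell+1}-pb_\ell\to\infty$. By compactness we may also assume that
\[
a_\ell\to a\in\Zp,\qquad u^{-a_\ell}(g_\ell-1)\to\theta=f\partial,\qquad f\neq0 .
\]
Conjugation by an integral power of $u$ changes $g_\ell$ by an operator of valuation at least $pb_\ell$. Therefore $\theta^p=\lim u^{-pa_\ell}(g_\ell^p-1)=0$. For $\gamma\in\Gamma_1$ we have $\gamma g_\ell\gamma^{-1}\in g_\ell\Gamma_{\ell+1}$, so
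\[
\gamma\theta\gamma^{-1}=(\gamma u/u)^{-a}\theta .
\]
The operator $\theta$ is $L$-linear and nilpotent, with kernel $L$. Hence $\theta^i$ identifies $\ker\theta^{i+1}/\ker\theta^i$ with a twist of $L$, for $0\leq i<p$.
\end{proof}

\begin{lemma}\label{lem:eigenvector}
If $V\neq0$ is a representation over $L$, then some twist $V(\lambda)$, $\lambda\in\Zp$, has a nonzero vector fixed by an open subgroup.
\end{lemma}

\begin{proof}
Suppose first that $V$ is analytic. Lemma \ref{lem:almost} gives almost invariant vectors $u^{a_j}x_j$ with $v(x_j)=0$. Pass to a subsequence along which $x_j\to x$ and $a_j\to a\in\Zp$. Then $x\neq0$ and $gx=(gu/u)^{-a}x$.

By Theorem \ref{thm:all}, it remains to pass from $\varphi^*V$ to $V$. Suppose that $(\varphi^*V)(\lambda)$ has a nonzero fixed vector. After changing $\lambda$ by an integer multiple of $q-1$, we may assume that $\lambda=p\lambda'$. As a group with $\Gamma$-action, $(\varphi^*V)(\lambda)$ is then $V(\lambda')\otimes_LL^{1/p}$. By Lemma \ref{lem:root-filtration} this is a successive extension of twists of $V$. One of them has a nonzero fixed vector.
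\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) follows from Theorem \ref{thm:all} and Lemma \ref{lem:strat}. Part (2) is Proposition \ref{prop:integral}.

For part (3), by Noetherian induction it suffices to find a submodule of the stated form in each nonzero $M$. We may assume that $I_{n-1}M=0$. If $M$ has $u$-torsion, let $V$ be the kernel of $u$ on $M$. Otherwise let $V=M[u^{-1}]$. In both cases some twist $V(\lambda)$ has nonzero invariants under an open normal subgroup of $S_n$. The quotient is a $p$-group, so $V(\lambda)^{S_n}\neq0$.

The group $\Sstab_n/S_n=k^\times$ acts on this $k$-space through powers of the reduction of $\omega$. After adjusting the component of $\lambda$ in $\mathbf Z/(p^n-1)$, we have $V(\lambda)^{\Sstab_n}\neq0$. Galois descent gives a nonzero $\Gstab_n$-invariant vector $x$. In the first case, $x$ spans a copy of $k(-\lambda)$ in $M$. In the second, $u^ax$ lies in $M$ for large $a$ and generates a copy of $A(a(q-1)-\lambda)$.
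\end{proof}

\appendix
\section{Isomorphisms between nearby formal groups}\label{app:iso}

We prove Lemma \ref{lem:iso}. Put
\[
e=v(u_h),\qquad b=e+q-1,\qquad N=C_0q^j-e,\qquad a=\frac{N}{4b(q+1)} .
\]
Choose $C_0$ so large that $a\geq\max\{b,4eq^j\}$ for every $j\geq1$.

Index the coordinates of $T$ by $h,\ldots,n-1$, and put $T_i=0$ for $i\geq n$. Choose $s$ with $s^{q-1}=u_h/(u_h+T_h)$ and $v(s-1)\geq N$. Let $G'$ be the $p$-typical law with parameters
\[
u_i'=s^{p^i-1}(u_i+T_i).
\]
Then $u'_h=u_h$ and $v(u_i'-u_i)\geq N$. If $\eta_i(\tau)=u_i'$ for all $i$ and $\tau$ satisfies the asserted bounds, then $\mathfrak a$ vanishes at $\tau$ and $\Xi(\tau)=T$. We solve these equations recursively.

\subsection{An estimate on a fixed disc}

Put $\tilde\tau_i=\varpi^{p^i-1}\tau_i$, and define $\tilde u_i$ and $\tilde u_i'$ in the same way. Since \eqref{eq:right-unit} is homogeneous, the $i$th equation is
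\[
\tilde u_h\tilde\tau_i^q-\tilde u_h^{p^i}\tilde\tau_i=\theta_i,\qquad
\theta_i=\tilde u'_{h+i}-\tilde u_{h+i}-\Lambda_i(\tilde u,\tilde\tau_1,\ldots,\tilde\tau_{i-1}).
\]
We have $v(\tilde u_h)=b$. By the Newton polygon, we can choose a root with
\begin{equation}\label{eq:root}
v(\tilde\tau_i)\geq\max\{v(\theta_i)-p^ib,\ (v(\theta_i)-b)/q\}.
\end{equation}

We claim that $v(\tilde\tau_i)\geq a$ for all $i$. As long as $4bp^i\leq N$, the first bound in \eqref{eq:root} gives inductively
\[
v(\tilde\tau_i)\geq N-b(p+\cdots+p^i)\geq N/2 .
\]
Now let $4bp^i>N$, and consider a monomial of $\Lambda_i$. If it has more than $q$ factors $\tilde\tau$, its valuation is at least $(q+1)a$ by induction. Otherwise those factors have total weight at most $q(p^{i-1}-1)$. The factors $\tilde u$ then have total weight at least $p^i$, and hence valuation at least $p^i>(q+1)a$. Thus $v(\theta_i)\geq(q+1)a$. Since $a\geq b$, the second bound in \eqref{eq:root} proves the claim.

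\subsection{Enlarging the disc}

For a series $y=\sum y_mX^m$, put $w_i(y)=\inf_m(v(y_m)+mp^{-ni})$. Let $y(X)=\sum^G_{i\geq1}\tau_iX^{p^i}$. The claim gives $w_0(y)\geq a$. The isomorphism $X+_Gy(X)$ from $G'$ to $G$ commutes with multiplication by $p$, so
\begin{equation}\label{eq:functional}
[p]_G(y(X))=y([p]_{G'}(X))+_G\bigl([p]_{G'}(X)-_G[p]_G(X)\bigr).
\end{equation}
The coefficients of $[p]_{G'}$ below degree $p^n$ have valuation at least $1$, so $w_{i+1}([p]_{G'})\geq p^{-ni}$. The right side of \eqref{eq:functional} therefore has $w_{i+1}$-valuation at least $\min\{w_i(y),N\}$.

Write $[p]_G(X)=U(X^q)$, where $U(Y)=u_hY+\cdots$ is integral. The series $U(u_hY)/u_h^2$ is integral with linear term $Y$, so $U^{-1}(u_h^2Z)\in u_hZ\,\cO_K[[Z]]$. Suppose that $i<j$ and $w_i(y)\geq aq^{-i}-e$. This bound exceeds $2e$. Applying $U^{-1}$ to \eqref{eq:functional} gives
\[
q\,w_{i+1}(y)\geq aq^{-i}-2e,\qquad\text{hence}\qquad w_{i+1}(y)\geq aq^{-i-1}-e .
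\]
By induction, $w_j(y)\geq3e\geq2$.

The series without constant term that satisfy $w_j\geq2$ form a group under $+_G$. The monomial $\tau_iX^{p^i}$ is the term of degree $p^i$ in $y-_G\sum^G_{1\leq m<i}\tau_mX^{p^m}$. Induction on $i$ now gives $v(\tau_i)+p^{i-nj}\geq2$. This proves Lemma \ref{lem:iso}.

\begin{thebibliography}{99}
\bibitem{Ax} J. Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra 15 (1970), 417--428.
\bibitem{BHN} T. Barthel, D. Heard and N. Naumann, \emph{On conjectures of Hovey--Strickland and Chai}, Selecta Math. 28 (2022); arXiv:2007.11552.
\bibitem{BMR} T. Barthel, L. Mann, R. Ray, T. Schlank, A. Senger, J. Weinstein and X. Zhou, \emph{On the chromatic splitting conjecture in coheight 1}, arXiv:2611.27879.
\bibitem{BSSW} T. Barthel, T. Schlank, N. Stapleton and J. Weinstein, \emph{On Hopkins' Picard group}, preprint, 2024.
\bibitem{BR} L. Berger and S. Rozensztajn, \emph{Decompletion of cyclotomic perfectoid fields in positive characteristic}, arXiv:2201.09688; \emph{Super-H\"older vectors and the field of norms}, arXiv:2209.02572.
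\bibitem{Chai} C.-L. Chai, \emph{The group action on the closed fiber of the Lubin--Tate moduli space}, Duke Math. J. 82 (1996), 725--754.
\bibitem{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem{HS} M. Hovey and N. Strickland, \emph{Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. 139 (1999), no. 666.
\bibitem{Katz} N. Katz, \emph{Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES 39 (1970), 175--232.
\bibitem{Landweber} P. Landweber, \emph{Annihilator ideals and primitive elements in complex bordism}, Illinois J. Math. 17 (1973), 273--284; \emph{Associated prime ideals and Hopf algebras}, J. Pure Appl. Algebra 3 (1973), 43--58.
\bibitem{Ma} C. Ma, \emph{Invariant primes in Lubin--Tate space and Hovey--Strickland at every height}, arXiv:2610.10072.
\bibitem{MvdP} B. H. Matzat and M. van der Put, \emph{Iterative differential equations and the Abhyankar conjecture}, J. Reine Angew. Math. 557 (2003), 1--52.
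\bibitem{OpenAI} OpenAI, \emph{Stabilizer orbits and thick tensor ideals of dualizable $K(n)$-local spectra}, preprint, 2026, github.com/openai/math.
\bibitem{Porat} G. Porat, \emph{Locally analytic vectors and decompletion in mixed characteristic}, arXiv:2407.19791.
\bibitem{Ravenel} D. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, 2nd ed., AMS Chelsea, 2004.
\bibitem{Scholze} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013), e1.
\bibitem{Sen} S. Sen, \emph{Continuous cohomology and $p$-adic Galois representations}, Invent. Math. 62 (1980), 89--116.
\bibitem{Weinstein} J. Weinstein, \emph{Semistable models for modular curves of arbitrary level}, Invent. Math. 205 (2016), 459--526.
\end{thebibliography}

\end{document}
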